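\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\bfN}{\mathbf N}
\newcommand{\F}{\mathbb F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sub}{\mathrm{sub}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Jet schemes and the exact regularity of the Chevalley map]{Point counts on the jet schemes of the nilpotent cone of $\gl_n$ and the exact regularity of the Chevalley map}
\author{Claude}
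\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any non-Archimedean local field. We determine the exact regularity of the densities obtained by pushing smooth compactly supported measures on $\gl_n(F)$ forward under the Chevalley map. For every $1\le r\le\infty$, the optimal H\"older exponent in $L^r$ is
$$\min_{2\le k\le n}\Big(\frac{1-1/r}{k}+\frac{k+1}{2r}\Big).$$
A logarithmic correction, which we also determine, occurs exactly when $r=1+k(k+1)/2$ with $2\le k<n$. We find the optimal Fourier decay for the Haar measure on integral matrices as well.

We use this to replace the dimension bounds of Aizenbud, Gourevitch, Kazhdan and Sayag on jet schemes by point counts with error terms of optimal order. For the nilpotent cone we compute the first two terms of the asymptotics explicitly. There is no restriction on the characteristic.
\end{abstract}

\maketitle
\tableofcontents

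\section{Introduction}

\subsection{Results on jet schemes}
Let $F$ be a non-Archimedean local field with ring of integers $O$, uniformizer $t$ and residue field $\F_q$. Put $O_m=O/t^m$. We index jet schemes so that $\cJ_m(\mathbf X)(R)=\mathbf X(R[t]/t^m)$. For $F=\F_q((t))$ we thus have $\mathbf X(O_m)=\cJ_m(\mathbf X)(\F_q)$.

\begin{notation}
Fix $n\ge2$. We write:
\begin{itemize}
\item $\g=\gl_n$, and $\fc$ for the affine space of monic polynomials of degree $n$ in $x$;
\item $p:\g\to\fc$ for the Chevalley map $p(A)=\det(x-A)$;
\item $\bfN=p^{-1}(x^n)$ for the nilpotent cone;
\item $\g_i$ for the $i$-th fiber power of $\g$ over $\fc$, which has dimension $i(n^2-n)+n$;
\item $\rho_\varphi$ for the density of $p_*(\varphi\,dA)$, where $\varphi\in C_c^\infty(\g(F))$ and the Haar measures give volume $1$ to $\g(O)$ and $\fc(O)$;
\item $\rho$ for this density when $\varphi=1_{\g(O)}$.
\end{itemize}
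We always use the continuous representative of $\rho_\varphi$ given by Theorem \ref{D}.
\end{notation}

Aizenbud, Gourevitch, Kazhdan and Sayag \cite[Theorems A--C]{AGKS} showed that, in positive characteristic, the dimensions of the jet schemes of $\bfN$, of the other fibers of $p$, and of $\g_i$ exceed the expected ones by a bounded amount. We prove a sharp counting theorem in each of the three cases.

\begin{introtheorem}[\S\ref{sec:jets}]\label{A}
Put $\beta_n=\prod_{j=1}^n\frac{1-q^{-j}}{1-q^{-1}}$. For $m\ge1$ and $a=\lceil m/n\rceil$,
$$\frac{\#\bfN(O_m)}{q^{m(n^2-n)}}=\beta_n\Big(1-\frac{(na-m)(q-1)+n-1}{q+1}\,q^{-a}\Big)+\mathrm O\big(q^{-2m/n}\big).$$
The implied constant depends only on $n$ and $F$.
\end{introtheorem}

\begin{introtheorem}[\S\ref{sec:jets}]\label{B}
There is a constant $C$, depending only on $n$, such that for all $F$, all $m\ge1$ and all $f\in\fc(O)$ we have $|\rho(f)-1|\le C/q$ and
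$$\left|\frac{\#\{A\in\g(O_m): p(A)\equiv f \bmod t^m\}}{q^{m(n^2-n)}}-\rho(f)\right|\le C\,q^{-\lceil (m+1)/n\rceil}.$$
Consequently, over $\bar\F_q$ the map $\cJ_m(p)$ is flat, and its fibers are reduced irreducible complete intersections of dimension $m(n^2-n)$.
\end{introtheorem}

By Theorem \ref{A}, the order of this error term is attained at $f=x^n$, for every $F$ and all large $m$.

\begin{introtheorem}[\S\ref{sec:jets}]\label{C}
For $i\ge2$ there are constants $c,C>0$, depending only on $n$ and $i$, such that for all $F$ and all $m\ge1$,
$$c\,q^{-2m-2}\le\int_{\fc(O)}\rho^i-\frac{\#\g_i(O_m)}{q^{m\dim\g_i}}\le C\,q^{-2m-2}.$$
\end{introtheorem}

\subsection{Results on pushforward of measures}
Let $L\subset O[x]$ be the lattice of polynomials of degree less than $n$. The $L^r$ modulus of continuity of a function $\Phi$ on $\fc(F)$ is
$$\omega_r(\Phi,m)=\sup_{h\in t^mL}\|\Phi(\cdot+h)-\Phi\|_r .$$
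For $1\le r\le\infty$ put
$$s(r)=\min_{2\le k\le n}\Big(\frac{1-1/r}{k}+\frac{k+1}{2r}\Big).$$
Let $\theta(r)=1/r$ if $r=1+k(k+1)/2$ for an integer $2\le k<n$, and $\theta(r)=0$ otherwise. Let $\mu_\sub$ be the orbital integral of the subregular nilpotent orbit (see \S\ref{ssec:germs}). Our main result is the following.

\begin{introtheorem}[\S\ref{sec:upper}, \S\ref{sec:lower}]\label{D}
Let $\varphi\in C_c^\infty(\g(F))$ and $1\le r\le\infty$.
\begin{enumerate}
\item The density $\rho_\varphi$ is continuous, and there is $C$ such that for all $m\ge1$,
$$\omega_r(\rho_\varphi,m)\le C\,m^{\theta(r)}q^{-s(r)m}.$$
\item Suppose that $\mu_\sub(\varphi)\ne0$, as is the case when $\varphi\ge0$ and $\varphi(0)>0$. Then there is $c>0$ such that for all $m\ge1$,
$$\omega_r(\rho_\varphi,m)\ge c\,m^{\theta(r)}q^{-s(r)m}.$$
\end{enumerate}
\end{introtheorem}

For $r=\infty$ this says that $\rho_\varphi$ is H\"older continuous with optimal exponent $1/n$. At the other end of the range,
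\begin{equation}\label{eq:linear}
s(r)=\frac12+\frac1r\qquad(1\le r\le4),
\end{equation}
so the optimal exponent in total variation is $3/2$. The values $r=4,7,11,\dots$ at which the minimizing $k$ changes are the convergence exponents in Tarry's problem \cite{AKC}.

Our last result gives the Fourier decay of $\rho$, with a constant that does not even depend on $n$. Let $\psi$ be an additive character of $F$ that is trivial on $O$ but not on $t^{-1}O$.

\begin{introtheorem}[\S\ref{sec:fourier}]\label{E}
There is an absolute constant $C$ such that for every surjective linear form $\eta:L\to O$ and every $m\ge1$,
$$\Big|\int_{\g(O)}\psi\big(t^{-m}\eta(p(A)-x^n)\big)\,dA\Big|\le C\,q^{-2m}.$$
If $\eta(h)=c\,h(0)$ with $c\in O^\times$, the integral is at least $q^{-2m}/4$.
\end{introtheorem}

\subsection{Background and motivation}
\subsubsection{Jet schemes}
In characteristic zero, the jet schemes of $\bfN$ are irreducible of the expected dimension, by the appendix of Eisenbud and Frenkel to \cite{Mus}. In characteristic larger than $n$, they have the expected dimension by \cite{BKV}. Results on dimension, including those of \cite{AGKS}, control the number of points for fixed $m$ as $q\to\infty$. For analysis over a given field one needs to fix $q$ and let $m\to\infty$, and the passage between the two regimes is the subject of a conjecture in \cite[\S12]{AGKS}. Theorems \ref{B} and \ref{C} are uniform in both parameters.

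\subsubsection{Densities}
In characteristic zero, $\rho_\varphi$ is bounded by Harish-Chandra's estimate for orbital integrals \cite{HC}, and continuous by the theorem of Aizenbud and Avni \cite{AA}. In positive characteristic, \cite[Theorems D and E]{AGKS} gives $\rho_\varphi\in L^r$ for $r<\infty$ assuming resolution of singularities, and boundedness in characteristic larger than $n/2$. Boundedness in general is conjectured there. The assumption on resolution was later removed by the same authors together with Avni \cite{AAGKS1}.

Theorems \ref{B} and \ref{D} contain the expected dimension and the conjectured boundedness. Our aim, however, is the next order: the exact size of the error terms and of the singularities of $\rho_\varphi$. We know of no earlier determination of the function $s(r)$, even in characteristic zero.

\subsection{Further related results}
The integrability result of \cite{AAGKS1} is extended to unitary groups in odd characteristic in \cite{AAGKS2}. Integrability exponents of pushforwards under general maps in characteristic zero are studied in \cite{GHS}. The function $\rho$ governs the eigenvalue statistics of $p$-adic random matrices, for which see \cite{SVP}. For $\varphi=1_{\g(O)}$, the series in \S\ref{sec:hess} is closely related to Yun's description of orbital integrals by zeta functions of orders \cite{Yun}.

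\subsection{Ideas of the proofs}
\subsubsection{Upper bounds}
We take two ideas from \cite{AAGKS1}: the map $p$ is affine in the last column, and its Jacobian in that column becomes a monomial on Hessenberg matrices. They give an expansion of $\rho_\varphi$ into locally constant functions $\rho_\lambda$, indexed by partitions. No descent to centralizers is involved, so inseparable elements need no separate treatment.

We then average over translations by scalar matrices. This bounds $\rho_\lambda$ by the proportion of roots modulo $t^{\lambda_1}$ of a monic polynomial in \emph{one} variable. The $L^r$ norm of this proportion is governed by clusters of $k$ roots, which produce the $k$-th term in $s(r)$.

Two further arguments make the estimate sharp. First, a large $\lambda_2$ forces an unlikely coincidence between differences of roots, so we can sum over $\lambda$ without loss. Second, for $r\le2$ the simple roots would contribute too much, and we cancel their contribution using Hensel's lemma.

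\subsubsection{Lower bounds and Theorem \ref{A}}
A computation on the subregular slice, taken from \cite[\S13]{AGKS}, expresses the subregular Shalika germ through the average valuation of the values of $f$ on $O$. We bound its oscillation from below by duality. It is a linear combination of dilates of $\rho_\varphi$, so the bound passes to $\rho_\varphi$. The same germ gives the second term in Theorem \ref{A}.

\subsubsection{The role of $\gl_n$}
We do not treat other reductive Lie algebras. For them the answer can depend on the characteristic. For example, in characteristic $2$ the determinant on $\mathfrak{sl}_2$ is $a^2+bc$, and a direct computation gives the exponent $\frac12+\frac1{2r}$ in place of $\frac12+\frac1r$.

\subsection{Structure of the paper}
In \S\ref{sec:prel} we fix notation, and in \S\ref{sec:sublevel} we estimate sublevel sets of polynomials. In \S\ref{sec:hess} we expand $\rho_\varphi$, and in \S\ref{sec:upper} we prove Theorem \ref{D}(1). In \S\ref{sec:germ} we compute the subregular germ, and in \S\ref{sec:lower} we deduce Theorem \ref{D}(2). Theorem \ref{E} is proved in \S\ref{sec:fourier}, and Theorems \ref{A}--\ref{C} in \S\ref{sec:jets}.

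\section{Notations and Preliminaries}\label{sec:prel}
\begin{enumerate}
\item We put $u=q^{-1}$ and $K=\GL_n(O)$. The valuation $v$ satisfies $v(t)=1$ and is extended to $\bar F$, whose valuation ring is $\bar O$.
\item The notation $X\ll Y$ means $X\le CY$, and $X\asymp Y$ means $X\ll Y\ll X$. The constant may depend on $n,r,F,\varphi$. With a subscript, as in $\ll_n$, it depends only on the listed parameters.
\item We put $f^z(x)=f(x+z)$. For $z\in O$, the map $f\mapsto f^z$ preserves $\fc(O)$ and the Haar measure.
\item We put $(t\cdot f)(x)=t^nf(x/t)$, so that $p(tA)=t\cdot p(A)$. The sets $t^j\cdot\fc(O)$ form a basis of neighborhoods of $x^n$.
\item We often use that $\prod_{j\ge1}(1-u^j)>1/4$. Equivalently, the sum of $q^{-|\lambda|}$ over all partitions $\lambda$ is less than $4$.
\end{enumerate}

Let $E_m$ be the operator that averages a function on $\fc(F)$ over the cosets of $t^mL$, and let $\Delta_m=E_m-E_{m-1}$. For a continuous compactly supported $\Phi$,
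\begin{equation}\label{eq:LP}
\|\Delta_{m+1}\Phi\|_r\le\|\Phi-E_m\Phi\|_r\le\omega_r(\Phi,m)\le2\sum_{l>m}\|\Delta_l\Phi\|_r .
\end{equation}
By the definition of $\rho$, for $f\in\fc(O)$ we have
\begin{equation}\label{eq:count}
\#\{A\in\g(O_m):p(A)\equiv f\bmod t^m\}=q^{m(n^2-n)}E_m\rho(f).
\end{equation}

\section{Sublevel sets of polynomials}\label{sec:sublevel}
We start with a standard estimate.

\begin{lemma}\label{lem:remez}
Given $d$ and $D$, there are $C,\varepsilon>0$, independent of $F$, with the following property. If $\Phi\in O[y_1,\dots,y_d]$ has degree at most $D$ and is nonzero modulo $t$, then for every real $b\ge0$,
$$\vol\{y\in O^d:v(\Phi(y))\ge b\}\le Cq^{-\varepsilon b}.$$
\end{lemma}
\begin{proof}
Assume $b>0$. For $d=1$ we have $v(\Phi(y))=\sum v(y-\alpha)$, where $\alpha$ runs over the roots of $\Phi$ in $\bar O$. So the volume is at most $Dq^{-b/D}$.

For $d>1$, expand $\Phi$ in powers of $y_d$ and choose a coefficient $\Phi_0$ that is nonzero modulo $t$. Induction handles the set where $v(\Phi_0)\ge b/2$. Outside it, fix $y_1,\dots,y_{d-1}$, divide the resulting polynomial by its content, and apply the case $d=1$ with $b/2$.
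\end{proof}

\begin{notation}
For $m\ge0$ and $f\in\fc(O)$ put
$$V_m(f)=\vol\{z\in O:v(f(z))\ge m\},$$
and extend $V_m$ by zero to $\fc(F)$. For an integer $0\le a\le m$ and $z\in O$ put
$$X_{a,z}=\{f\in\fc(O):f(z+t^ax)\in t^mO[x]\}.$$
This set depends on $z$ only modulo $t^a$. It is empty if $a<m/n$. Otherwise its volume is $q^{-\sum_{i=0}^{n-1}(m-ia)_+}$, where $b_+=\max(b,0)$.

Let $a(f)$ be the least $a$ such that $f$ lies in some $X_{a,z}$, with $a(f)=\infty$ if there is none. For $r<\infty$ put
$$S_r(m)=\sum_{m/n\le a\le m}\ \sum_{z\in O/t^a}q^{-ar}\vol X_{a,z}.$$
Then
\begin{equation}\label{eq:af}
\int_{\fc(O)}q^{-ra(f)}\,df\le S_r(m).
\end{equation}
\end{notation}

The next lemma is a version of the Phong--Stein--Sturm description of sublevel sets. See \cite{HW} for its non-Archimedean form.

\begin{lemma}\label{lem:discs}
We have $V_m(f)\le nq^{-a(f)}$. Hence $\|V_m\|_\infty\le nq^{-\lceil m/n\rceil}$, and $\|V_m\|_r\le nS_r(m)^{1/r}$ for $r<\infty$.
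\end{lemma}
\begin{proof}
For a root $\alpha$ of $f$, let $Z_\alpha$ be the set of $z\in O$ such that $v(f(z))\ge m$ and no root is closer to $z$ than $\alpha$. Suppose that $Z_\alpha\ne\emptyset$. Choose $z\in Z_\alpha$ with $b=v(z-\alpha)$ minimal, and put $a=\min(\lceil b\rceil,m)$. Then $Z_\alpha\subset z+t^aO$, so it suffices to prove that $f\in X_{a,z}$.

This is clear if $a=m$. Otherwise let $w\in z+t^a\bar O$. For every root $\alpha'$ we have $v(w-z)\ge b\ge v(z-\alpha')$, and so $v(w-\alpha')\ge v(z-\alpha')$. Thus $v(f(w))\ge m$. Since $\bar O$ has an infinite residue field, all coefficients of $f(z+t^ax)$ are divisible by $t^m$.
\end{proof}

\begin{lemma}\label{lem:S}
For $2<r<\infty$ and $m\ge1$ we have $S_r(m)^{1/r}\asymp m^{\theta(r)}q^{-s(r)m}$. Moreover, $S_3(m)\le4q^{-2m-\lceil m/2\rceil}$.
\end{lemma}
\begin{proof}
We have $S_r(m)=\sum_a q^{-\kappa(a)}$, where
$$\kappa(a)=(r-1)a+\sum_{i=0}^{n-1}(m-ia)_+ .$$
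The function $\kappa$ is convex on $[m/n,m]$. For $1\le k<n$ it has slope $r-1-k(k+1)/2$ on $[\frac m{k+1},\frac mk]$. For $1\le k\le n$,
$$\kappa(m/k)=m\Big(\frac{r-1}k+\frac{k+1}2\Big).$$
The slope on $[m/2,m]$ is positive, so the minimum of $\kappa$ is $rs(r)m$. It is attained on an interval of length $\asymp m$ if $\theta(r)\ne0$, and at a single point otherwise. Away from the minimum the terms decrease geometrically. This proves the first claim. The second holds because $\kappa(a)\ge 5m/2+|a-m/2|$ when $r=3$.
\end{proof}

\section{The Hessenberg expansion}\label{sec:hess}
\begin{notation}
Let $\lambda$ run over the sequences of integers $\lambda_1\ge\dots\ge\lambda_n=0$. Put $|\lambda|=\sum\lambda_i$ and $k_j=\lambda_j-\lambda_{j+1}$.
\begin{itemize}
\item $Y_\lambda$ is the set of $n\times(n-1)$ matrices $y$ over $O$ with $y_{j+1,j}=t^{k_j}$ and $y_{ij}=0$ for $i>j+1$. It carries the Haar probability measure in the \emph{free entries} $y_{ij}$, $i\le j$.
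\item $(y|w)$ is the square matrix obtained from $y$ by appending a column $w\in F^n$.
\item $P_j$, for $0\le j<n$, is the characteristic polynomial of the upper left $j\times j$ block of $y$.
\item $\gamma=\prod_{j=1}^{n-1}(1-u^j)$.
\end{itemize}
\end{notation}

The following is an integral form of the modification used in \cite{AAGKS1}.

\begin{lemma}\label{lem:hess}
If $\Phi$ is a bounded measurable function on $\g(O)$ that is invariant under conjugation by $K$, then
$$\int_{\g(O)}\Phi=\gamma\sum_\lambda q^{-|\lambda|}\int_{Y_\lambda}\int_{O^n}\Phi(y|w)\,dw\,dy .$$
\end{lemma}
\begin{proof}
Take a Haar random matrix. We bring its row $j+1$ to the required form for $j=n-1,\dots,1$ in turn. At each stage, the first $j$ entries of this row form a uniformly distributed vector in $O^j$. The least valuation of its entries equals $k_j$ with probability $(1-u^j)u^{jk_j}$.

Conjugation by an element of $\GL_j(O)\subset K$, depending only on this vector, turns it into $(0,\dots,0,t^{k_j})$. The rest of this row is unchanged. So are the lower rows, since their first $j$ entries vanish. The top $j$ rows undergo a measure preserving linear map. Hence the entries not yet prescribed remain independent and uniform. Finally, $\sum_j jk_j=|\lambda|$.
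\end{proof}

Expansion of the determinant along the last column gives
\begin{equation}\label{eq:column}
p(y|w)=xP_{n-1}-\sum_{i=1}^n t^{\lambda_i}w_iP_{i-1}.
\end{equation}
The polynomials $P_0,\dots,P_{n-1},xP_{n-1}$ are monic of degrees $0,\dots,n$. They therefore form an $O$-basis of the polynomials of degree at most $n$. Let $\xi_1,\dots,\xi_{n+1}$ be the dual basis. By \eqref{eq:column}, the unique matrix $(y|w)$ with characteristic polynomial $f\in\fc(F)$ is
$$H(y,f)=(y|w),\qquad w_i=-t^{-\lambda_i}\xi_i(f).$$

Define an operator $T_y$ on polynomials of degree at most $n$ by
$$(T_yh)(z)=\xi_1(h^z).$$
It commutes with the shifts $h\mapsto h^z$. Since $\xi_1(1)=1$, it sends $x^j$ to a monic polynomial of degree $j$ over $O$. Thus it preserves $L$, and it acts on $\fc(O)$ as a measure preserving bijection. The matrix entries of $\xi_i$, $T_y$ and $T_y^{-1}$ are polynomials over $O$ in the free entries of $y$, of degree bounded in terms of $n$.

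Say that $\varphi$ has \emph{level} $\nu\ge0$ if it is supported in $\g(O)$, satisfies $|\varphi|\le1$, and is invariant under conjugation by $K$ and under translation by $t^\nu\g(O)$. For example, $1_{\g(O)}$ has level $0$.

\begin{prop}\label{prop:expansion}
Let $\varphi$ have level $\nu$, and put
\begin{equation}\label{eq:rholambda}
\rho_\lambda(f)=\int_{Y_\lambda}\int_O\varphi\big(z+H(y,f^z)\big)\,dz\,dy .
\end{equation}
\begin{enumerate}
\item We have $\|\rho_\lambda\|_1\le q^{-|\lambda|}$, and $\rho_\varphi=\gamma\sum_\lambda\rho_\lambda$ in $L^1$.
\item The function $\rho_\lambda$ is supported in $\fc(O)$ and invariant under $t^{\lambda_1+\nu}L$. In particular, $\Delta_m\rho_\lambda=0$ if $\lambda_1<m-\nu$.
\item The integrand in \eqref{eq:rholambda} vanishes unless $v((T_yf)(z))\ge\lambda_1$ and $v(\xi_2(f^z))\ge\lambda_2$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:hess} to $\varphi\cdot(\Psi\circ p)$, where $\Psi$ is a test function on $\fc(F)$. Adding a scalar $z\in O$ preserves $Y_\lambda\times O^n$ and its measure. So we may replace $(y|w)$ by $z+(y|w)$ and average over $z$.

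Now change the variable $w$ to $f=p(z+(y|w))$, so that $(y|w)=H(y,f^z)$. By \eqref{eq:column} we have $df=q^{-|\lambda|}dw$. This gives (1). Parts (2) and (3) follow from the formula for $H$.
\end{proof}

\section{Proof of the upper bound in Theorem \ref{D}}\label{sec:upper}
Averaging $\varphi$ over $K$ does not change $\rho_\varphi$. A homothety of $\g(F)$ changes $\rho_\varphi$ only by a scalar and a linear change of coordinates. We may therefore assume in this section that $\varphi$ has level $\nu$. We write $\varepsilon$ for positive constants that depend only on $n$.

\subsection{The range $r>2$}
\begin{lemma}\label{lem:gain}
For $f\in\fc(O)$, let $B_f$ be the set of $y\in Y_\lambda$ such that $H(y,f^z)\in\g(O)$ for some $z\in O$. Then $\vol B_f\ll_n q^{-\varepsilon\lambda_2}$.
\end{lemma}
\begin{proof}
We may assume that $\lambda_2>0$. Choose $2\le j\le n-1$ with $k_j\ge\lambda_2/n$. Let $\zeta_1,\dots,\zeta_j$ be the roots of $P_j$, and put
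$$\Phi(y)=\prod_{i\ne i'}\ \prod_{\alpha,\alpha'}(\zeta_i-\zeta_{i'}-\alpha+\alpha').$$
Here $\alpha$ and $\alpha'$ run independently over the roots of $f$, with multiplicity. By symmetry, $\Phi$ is a polynomial over $O$ in the free entries, of degree bounded in terms of $n$.

Set the entries above the diagonal equal to zero. Then $\zeta_i=y_{ii}$, and each factor of $\Phi$ is a linear polynomial with nonzero reduction. Hence $\Phi$ is nonzero modulo $t$.

Let $y\in B_f$, and let $z$ be as in the definition of $B_f$. Modulo $t^{k_j}$ the matrix $H(y,f^z)$ is block triangular, so $P_j$ divides $f^z$ modulo $t^{k_j}$. Thus $v(f(\zeta_i+z))\ge k_j$. For each $i$ there is therefore a root $\alpha_i$ of $f$ with $v(\zeta_i+z-\alpha_i)\ge k_j/n$. Subtracting eliminates $z$:
$$v(\zeta_1-\zeta_2-\alpha_1+\alpha_2)\ge k_j/n .$$
All factors of $\Phi(y)$ are integral, so $v(\Phi(y))\ge\lambda_2/n^2$. Now apply Lemma \ref{lem:remez}.
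\end{proof}

\begin{prop}\label{prop:large}
The series $\sum\rho_\lambda$ converges uniformly, so $\rho_\varphi$ is continuous. For $2\le r\le\infty$ and $m\ge1$,
$$\|\Delta_m\rho_\varphi\|_r\ll_n\sum_{l\ge(m-\nu)_+}\|V_l\|_r .$$
\end{prop}
\begin{proof}
By Proposition \ref{prop:expansion}(3) and H\"older's inequality, for $f\in\fc(O)$ we have
$$|\rho_\lambda(f)|\le\int_{B_f}V_{\lambda_1}(T_yf)\,dy\le(\vol B_f)^{1-1/r}\Big(\int_{Y_\lambda}V_{\lambda_1}(T_yf)^r\,dy\Big)^{1/r},$$
with the usual modification for $r=\infty$. Each $T_y$ preserves the measure, and $1-1/r\ge1/2$. So Lemma \ref{lem:gain} gives
$$\|\rho_\lambda\|_r\ll_n q^{-\varepsilon\lambda_2}\|V_{\lambda_1}\|_r .$$
At most $(\lambda_2+1)^n$ sequences $\lambda$ have given $\lambda_1$ and $\lambda_2$. Hence
$$\sum_{\lambda:\,\lambda_1=l}\|\rho_\lambda\|_r\ll_n\|V_l\|_r .$$
For $r=\infty$, this and Lemma \ref{lem:discs} give uniform convergence. The estimate follows from Proposition \ref{prop:expansion}(2).
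\end{proof}

\subsection{The case $r=1$}
\begin{prop}\label{prop:one}
For $m\ge1$ we have $\|\Delta_m\rho_\varphi\|_1\ll_n q^{2\nu-m-\lfloor m/2\rfloor}$.
\end{prop}
\begin{proof}[Idea of the proof]
The integral over $z$ in \eqref{eq:rholambda} is concentrated near the roots of $T_yf$. Where the derivative of $T_yf$ is not too small, a perturbation of $f$ can be undone by a measure preserving change of $z$. The remaining part has small mass.
\end{proof}
\begin{proof}
Put $e=\lfloor m/2\rfloor$. Only those $\lambda$ with $\lambda_1\ge m-\nu$ contribute.

\smallskip\noindent\emph{Step 1. Large $\lambda_2$.}
By Proposition \ref{prop:expansion}(1), the terms with $\lambda_2>m-e-\nu$ contribute
$$\ll_n q^{-(m-\nu)-(m-e-\nu)}\le q^{2\nu-m-e}.$$

Assume from now on that $\lambda_2\le m-e-\nu$. On $\fc(O)$ write $\rho_\lambda=\rho_\lambda^{\rm good}+\rho_\lambda^{\rm bad}$, where $\rho_\lambda^{\rm good}$ is the part of \eqref{eq:rholambda} with $v((T_yf)'(z))<e$.

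\smallskip\noindent\emph{Step 2. We have $\Delta_m\rho_\lambda^{\rm good}=0$.}
We may assume $e\ge1$. Fix $y\in Y_\lambda$, $f\in\fc(O)$ and $\tilde f\in f+t^{m-1}L$. Put $g=T_yf$ and $\tilde g=T_y\tilde f$, so that $\tilde g\equiv g$ modulo $t^{m-1}$.

For $0\le d<e$, the set $\{z\in O:v(g'(z))=d\}$ is the same for $g$ and $\tilde g$. It is a disjoint union of discs $D=z_0+t^{d+1}O$. By Hensel's lemma, $g$ maps $D$ bijectively onto $g(z_0)+t^{2d+1}O$, multiplying all distances by $q^{-d}$. Since $m-1\ge2d+1$, the map $\tilde g$ does the same and has the same image. Thus $\sigma=\tilde g^{-1}\circ g$ is an isometry of $D$. In particular it preserves the measure. Moreover,
$$v(\sigma(z)-z)=v\big(g(z)-\tilde g(z)\big)-d\ge m-e .$$

Compare the last columns of $H(y,f^z)$ and $H(y,\tilde f^{\sigma(z)})$. Their first entries are equal, because $\tilde g(\sigma(z))=g(z)$. Their other entries agree modulo $t^{m-e-\lambda_2}$, and hence modulo $t^\nu$. Also $\sigma(z)\equiv z$ modulo $t^\nu$. Therefore
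$$\varphi\big(z+H(y,f^z)\big)=\varphi\big(\sigma(z)+H(y,\tilde f^{\sigma(z)})\big).$$
Integrating, we get $\rho_\lambda^{\rm good}(f)=\rho_\lambda^{\rm good}(\tilde f)$, which proves the claim.

\smallskip\noindent\emph{Step 3. We have $\|\rho_\lambda^{\rm bad}\|_1\ll_n q^{-\lambda_1-e-\varepsilon b}$, where $b=\min(\lambda_2,e)$.}
For fixed $y$ and $z$, substitute $g=T_y(f^z)$ for $f$. Write $g=g_0+g_1x+x^2G$, with $G$ monic of degree $n-2$. By Proposition \ref{prop:expansion}(3), the norm is at most the volume of the set of $(y,g)\in Y_\lambda\times\fc(O)$ with
$$v(g_0)\ge\lambda_1,\qquad v(g_1)\ge e,\qquad v(\xi_2(T_y^{-1}g))\ge\lambda_2 .$$
These conditions imply that $v(\Phi(y,G))\ge b$, where
$$\Phi(y,G)=\xi_2\big(T_y^{-1}(x^2G)\big).$$
The conditions on $g_0$ and $g_1$ have probability $q^{-\lambda_1-e}$ and are independent of $(y,G)$. This settles the case $b=0$. If $b>0$ then $n\ge3$, and by Lemma \ref{lem:remez} it suffices to check that $\Phi$ is nonzero modulo $t$.

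Set the entries of $y$ above the diagonal equal to zero. Then $P_j=\prod_{i\le j}(x-y_{ii})$, and so
$$\xi_1(h)=h(y_{11}),\qquad \xi_2(h)=\frac{h(y_{22})-h(y_{11})}{y_{22}-y_{11}},\qquad T_yh=h^{y_{11}} .$$
Hence $\Phi$ specializes to $(y_{22}-y_{11})\,G(y_{22}-y_{11})$, which is nonzero modulo $t$.

\smallskip\noindent\emph{Step 4. Summation.}
Since $\lambda_2\le m-e\le e+1$, we have $b\ge(\lambda_2-1)_+$. So the sum of the bounds from Step 3 over all $\lambda$ with $\lambda_1\ge m-\nu$ is $\ll_n q^{\nu-m-e}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(1)]
Continuity is part of Proposition \ref{prop:large}. By \eqref{eq:LP} it suffices to prove that
$$\|\Delta_m\rho_\varphi\|_r\ll m^{\theta(r)}q^{-s(r)m}.$$
For $2<r\le\infty$ this follows from Proposition \ref{prop:large} and Lemmas \ref{lem:discs} and \ref{lem:S}. For $r=1$ it is Proposition \ref{prop:one}. For $1<r\le2$, interpolate between $r=1$ and $r=3$ by H\"older's inequality and use \eqref{eq:linear}.
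\end{proof}

\begin{cor}\label{cor:two}
For $m\ge1$ we have $\|\Delta_m\rho\|_2^2\ll_n q^{-2m}$.
\end{cor}
\begin{proof}
Here $\nu=0$, so $\|\Delta_m\rho\|_1\ll_n q^{-m-\lfloor m/2\rfloor}$. Proposition \ref{prop:large} and Lemmas \ref{lem:discs} and \ref{lem:S} give $\|\Delta_m\rho\|_3^3\ll_n q^{-2m-\lceil m/2\rceil}$. Now use $\|\Phi\|_2^4\le\|\Phi\|_1\|\Phi\|_3^3$.
\end{proof}

\section{The subregular germ}\label{sec:germ}
For a monic polynomial $f\in O[x]$ put
$$\Gamma(f)=\int_Ov(f(z))\,dz-\frac{\deg f}{q-1}.$$
Using $\int_Ov(z)\,dz=1/(q-1)$, one checks that
\begin{equation}\label{eq:Gamma}
\Gamma(xf)=\Gamma(f),\qquad\Gamma(t\cdot f)=u\,\Gamma(f),\qquad\Gamma(x^2-t)=u-\frac2{q-1}\ne0 .
\end{equation}
On $\fc(O)$ we have $\Gamma=\sum_{l\ge1}V_l-n/(q-1)$, and the series converges uniformly. We extend $\Gamma$ by zero to $\fc(F)$.

\subsection{The subregular slice}
The computation of the density in the next lemma comes from \cite[\S13]{AGKS}. We check that the slice is transversal in every characteristic.

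\begin{lemma}\label{lem:slice}
There is $\varphi_0\in C_c^\infty(\g(F))$ such that
$$\rho_{\varphi_0}=1+(n-1)u+(1-u)\Gamma\quad\text{on }\fc(O).$$
For $n=2$ one can take $\varphi_0=1_{\g(O)}$.
\end{lemma}
\begin{proof}
Let $y_\alpha$ be the $n\times(n-1)$ matrix with subdiagonal $(\alpha,1,\dots,1)$ and all other entries zero. Consider the matrices
$$A=z+(y_\alpha|w),\qquad(z,\alpha,w)\in O^{n+2}.$$

We claim that the map $K\times O^{n+2}\to\g(F)$ given by $kAk^{-1}$ is a submersion. It suffices to check this at $k=1$. Let $Z$ be orthogonal, for the trace form, to the image of the differential. Then $AZ=ZA$, $\tr Z=0$, $Z_{12}=0$, and the last row of $Z$ vanishes.

Comparing the rows $i=n,\dots,3$ of $AZ$ and $ZA$ in turn shows that the rows $n-1,\dots,2$ of $Z$ vanish. Hence $Z_{11}=\tr Z=0$. For $2\le j<n$, comparing the entries in position $(1,j)$ gives $Z_{1,j+1}=0$. Thus $Z=0$, as claimed.

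The pushforward of the Haar probability measure on $K\times O^{n+2}$ therefore has the form $\varphi_0\,dA$ with $\varphi_0\in C_c^\infty(\g(F))$. For $n=2$, the variables $(z,\alpha,w)$ are linear coordinates on $\g(O)$, so $\varphi_0=1_{\g(O)}$.

As in \eqref{eq:column}, the polynomial $f=p(A)$ satisfies
$$f^z=x^n-\sum_{i\ge2}w_ix^{i-1}-\alpha w_1 .$$
The product $\alpha w_1$ has density $(1-u)(1+v(\cdot))$ on $O$. Hence $\rho_{\varphi_0}(f)=(1-u)\int_O(1+v(f(z)))\,dz$, which is the required formula.
\end{proof}

\subsection{The germ expansion}\label{ssec:germs}
For each partition $(n_i)$ of $n$, fix a standard parabolic subgroup $P$ with these block sizes. Let $\fn_P$ be its nilradical, and put
$$\mu_P(\varphi)=\int_K\int_{\fn_P(F)}\varphi(kXk^{-1})\,dX\,dk,\qquad d_P=\binom n2-\dim\fn_P=\sum_i\binom{n_i}2 .$$
Exactly one $P$ has $d_P=0$, and exactly one has $d_P=1$. The distribution attached to the latter is $\mu_\sub$.

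The $\mu_P$ form a basis of the space of $\GL_n(F)$-invariant distributions on $\bfN(F)$ \cite{How}. We recall why this holds in any characteristic. They are invariant by the Iwasawa decomposition. They are linearly independent, because the largest Jordan type in the support of $\mu_P$ is the partition dual to $(n_i)$. Finally, each nilpotent orbit carries at most one invariant distribution up to a scalar, so the dimension of the space is at most the number of orbits \cite[\S1]{BZ}.

The next proposition is Shalika's expansion \cite{Sha} with its second term made explicit. For the subregular germ of $p$-adic $\GL_n$, see also \cite{Rep}.

\begin{prop}\label{prop:germ}
There is a constant $b\ne0$ such that for every $\varphi\in C_c^\infty(\g(F))$ we have, in a neighborhood of $x^n$,
$$\rho_\varphi=\rho_\varphi(x^n)+b\,\mu_\sub(\varphi)\,\Gamma+\sum_{d=2}^{\binom n2}R_d .$$
Here the functions $R_d$ are continuous and satisfy $R_d(t\cdot f)=q^{-d}R_d(f)$ near $x^n$.
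\end{prop}
\begin{proof}
Suppose first that all $\mu_P(\varphi)$ vanish. Then $\varphi|_{\bfN(F)}$ is killed by all invariant distributions. So it is a finite sum of differences between a test function on $\bfN(F)$ and a conjugate of it. Extend these test functions to $\g(F)$ and subtract the differences from $\varphi$. This does not change $\rho_\varphi$, and the new function has compact support disjoint from $\bfN(F)$. Thus $\rho_\varphi=0$ near $x^n$.

Choose functions $\varphi_P$ dual to the $\mu_P$, and put $\Gamma_P=\rho_{\varphi_P}$. These are continuous by Theorem \ref{D}(1). By the first paragraph, every $\varphi$ satisfies
$$\rho_\varphi=\sum_P\mu_P(\varphi)\Gamma_P\quad\text{near }x^n .$$

For $\varphi^t(A)=\varphi(tA)$, a change of variables gives
$$\mu_P(\varphi^t)=q^{\dim\fn_P}\mu_P(\varphi),\qquad\rho_{\varphi^t}(f)=q^{\binom n2}\rho_\varphi(t\cdot f).$$
Taking $\varphi=\varphi_P$, we get $\Gamma_P(t\cdot f)=q^{-d_P}\Gamma_P(f)$ near $x^n$. By continuity, the germ with $d_P=0$ is constant, and the others vanish at $x^n$.

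Finally, expand $\rho_{\varphi_0}$ and compare with Lemma \ref{lem:slice}. Let $P$ be the subgroup with $d_P=1$. The components on which $f\mapsto t\cdot f$ acts with eigenvalue $u$ must agree, so $\mu_\sub(\varphi_0)\Gamma_P=(1-u)\Gamma$ near $x^n$. The germ of $\Gamma$ is nonzero by \eqref{eq:Gamma}. Hence $\Gamma_P=b\Gamma$ near $x^n$ with $b\ne0$.
\end{proof}

\section{Proof of the lower bound in Theorem \ref{D}}\label{sec:lower}
\begin{prop}\label{prop:lower}
For $1\le r\le\infty$ and $m\ge2$ we have $\|\Delta_m\Gamma\|_r\gg m^{\theta(r)}q^{-s(r)m}$.
\end{prop}
\begin{proof}
We have $E_mV_l=V_l$ for $l\le m$, and $E_mV_l=u^{l-m}V_m$ for $l\ge m$. It follows that
$$(1-u)\Delta_m\Gamma=V_m-uV_{m-1}=:D_m .$$

\smallskip\noindent\emph{Step 1. For $m/n\le a\le m$, the mean of $D_m$ on $X_{a,z}$ is $(1-u)q^{-a}$.}
We may assume that $z=0$. Write
$$D_m(f)=\int_O\big(1_{t^mO}-u1_{t^{m-1}O}\big)(f(w))\,dw .$$
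If $v(w)\ge a$, the integrand equals $1-u$ for all $f\in X_{a,0}$.

Suppose that $v(w)<a$. On $X_{a,0}$, the coefficient of $x$ in $f$ is uniform in $t^{m-a}O$ and independent of the other coefficients. So the distribution of $f(w)$ is invariant under translation by $t^{m-1}O$, and the integrand has mean zero. This proves the claim.

Taking $a=\lceil m/n\rceil$ settles the case $r=\infty$.

\smallskip\noindent\emph{Step 2. The range $2<r<\infty$.}
Put
$$\tau=\sum_{m/n\le a\le m}\ \sum_{z\in O/t^a}q^{-a(r-1)}1_{X_{a,z}} .$$
By Step 1, $\int D_m\tau=(1-u)S_r(m)$.

For given $f$ and $a$, the number of $z\in O/t^a$ with $f\in X_{a,z}$ is at most $q^aV_m(f)$, which is at most $nq^{a-a(f)}$ by Lemma \ref{lem:discs}. Since $r>2$,
$$\tau(f)\le n\sum_{a\ge a(f)}q^{a-a(f)-a(r-1)}\ll q^{-(r-1)a(f)} .$$
So \eqref{eq:af} gives $\int\tau^{r/(r-1)}\ll S_r(m)$. By H\"older's inequality, $\|D_m\|_r\gg S_r(m)^{1/r}$. Now apply Lemma \ref{lem:S}.

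\smallskip\noindent\emph{Step 3. The range $1\le r\le2$.}
Define $0<\alpha<1$ by $\frac13=\frac\alpha r+\frac27(1-\alpha)$. Then
$$\|D_m\|_3\le\|D_m\|_r^\alpha\,\|D_m\|_{7/2}^{1-\alpha}.$$
The left side is $\gg q^{-s(3)m}$ by Step 2. Lemmas \ref{lem:discs} and \ref{lem:S} give $\|D_m\|_{7/2}\ll q^{-s(7/2)m}$. The claim follows from \eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(2)]
Choose a polynomial $\sum_j c_jX^j$ that vanishes at $q^{-d}$ for all $0\le d\le\binom n2$ with $d\ne1$, but not at $q^{-1}$. By Proposition \ref{prop:germ} and \eqref{eq:Gamma}, there are $l\ge0$ and $c\ne0$ such that
$$\sum_jc_j\,\rho_\varphi(t^{j+l}\cdot f)=c\,\Gamma(f)\qquad\text{for all }f\in\fc(O).$$
Each map $f\mapsto t^{j+l}\cdot f$ scales the Haar measure by a constant, and its linear part sends $t^mL$ into itself. Hence $\omega_r(\Gamma,m)\ll\omega_r(\rho_\varphi,m)$. Proposition \ref{prop:lower} and \eqref{eq:LP} finish the proof.
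\end{proof}

\section{Proof of Theorem \ref{E}}\label{sec:fourier}
Apply Lemma \ref{lem:hess} and integrate over $w$ using \eqref{eq:column}. The absolute value of the integral is then at most
\begin{equation}\label{eq:fourier}
\sum_\lambda q^{-|\lambda|}\vol\{y\in Y_\lambda:v(\eta(P_{i-1}))\ge m-\lambda_i\text{ for }1\le i\le n\}.
\end{equation}
Let $j$ be minimal such that $\eta(x^j)$ is a unit. Then $\eta(P_j)$ is a unit, so only those $\lambda$ with $\lambda_{j+1}\ge m$ contribute.

\smallskip\noindent\emph{Case 1: $j\ge1$.}
Then $\lambda_1,\lambda_2\ge m$, so \eqref{eq:fourier} is at most $16q^{-2m}$.

\smallskip\noindent\emph{Case 2: $j=0$.}
Then $\lambda_1\ge m$. Since $\eta(P_1)=\eta(x)-y_{11}\eta(1)$, the condition on $P_1$ has probability at most $q^{\lambda_2-m}$. For $n=2$ we have $\lambda_2=0$, and we are done.

Let $n\ge3$, and put $b=m-\lambda_3-\lambda_1+\lambda_2$. We have
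$$P_2=(x-y_{22})P_1-t^{\lambda_1-\lambda_2}y_{12}.$$
Given $y_{11}$ and $y_{22}$, the condition on $P_2$ therefore has probability at most $\min(1,q^{-b})\le q^{-b/2}$. So the term of \eqref{eq:fourier} indexed by $\lambda$ is at most
$$q^{-2m}\cdot q^{-(\lambda_1-m+\lambda_2+\lambda_3)/2}\cdot q^{-\sum_{i\ge4}\lambda_i}.$$
The sum over $\lambda$ of the product of the last two factors is bounded by an absolute constant. This proves the upper bound.

\smallskip
For $\eta(h)=c\,h(0)$, the integrand is $\psi(\pm t^{-m}c\det A)$. Integration over the last column gives the probability that all maximal minors of the first $n-1$ columns vanish modulo $t^m$. The first $n-2$ columns are linearly independent modulo $t$ with probability more than $1/4$. In that case the next column lies in their span modulo $t^m$ with probability $q^{-2m}$. This proves the lower bound.\qed

\section{Proof of Theorems \ref{A}, \ref{B} and \ref{C}}\label{sec:jets}
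We write $\rho^{(n)}$ for $\rho$ when $n$ varies. We need the following instance of parabolic descent.

\begin{lemma}\label{lem:descent}
For $z\in O$ and monic $g\in O[x]$ of degree $n-1$,
$$\rho^{(n)}((x-z)g)=\frac{1-u^n}{1-u}\,\rho^{(n-1)}(g).$$
\end{lemma}
\begin{proof}
For a test function $\Psi(z,g)$, we compute in two ways the integral
$$I=\int_{\g(O)}\ \sum_{z\in O:\ p(A)(z)=0}\Psi\Big(z,\frac{p(A)}{x-z}\Big)\,dA .$$
The map $(z,g)\mapsto(x-z)g$ has Jacobian $\pm g(z)$. Hence
$$I=\iint\rho^{(n)}((x-z)g)\,|g(z)|\,\Psi(z,g)\,dz\,dg .$$

For almost every $A$, the roots of $p(A)$ in $O$ correspond bijectively to the eigenlines of $A$ in $F^n$. The projective space consists of $(q^n-1)/(q-1)$ residue classes, which $K$ permutes transitively. Pairs consisting of $A\in\g(O)$ and an eigenline in the class of the first coordinate line are parametrized by
$$A=\begin{pmatrix}1&0\\ b&1\end{pmatrix}\begin{pmatrix}z&*\\0&B\end{pmatrix}\begin{pmatrix}1&0\\-b&1\end{pmatrix},$$
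where $b\in tO^{n-1}$ and the middle matrix is integral. The Jacobian is $\pm\det(z-B)$, and $b$ ranges over a set of volume $q^{1-n}$. Hence
$$I=\frac{1-u^n}{1-u}\iint\rho^{(n-1)}(g)\,|g(z)|\,\Psi(z,g)\,dz\,dg .$$
This proves the identity almost everywhere, and both of its sides are continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Lemma \ref{lem:descent}, Lemma \ref{lem:slice} for $n=2$, and \eqref{eq:Gamma} show that the function
$$R=\rho-\beta_n\Big(1+\frac{1-u}{1+u}\,\Gamma\Big)$$
vanishes at $x^{n-2}g$ for every monic quadratic $g\in O[x]$. Evaluate the expansion of Proposition \ref{prop:germ} at $t^j\cdot\big(x^{n-2}(x^2-t)\big)$ and let $j\to\infty$. We find that its constant term is $\beta_n$, and that the coefficient of $\Gamma$ is $\beta_n\frac{1-u}{1+u}$. Thus $R=\sum_{d\ge2}R_d$ near $x^n$, and so $|R|\ll q^{-2j}$ on $t^j\cdot\fc(O)$.

Since $x^n+t^mL\subset t^{\lfloor m/n\rfloor}\cdot\fc(O)$, we obtain
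$$E_m\rho(x^n)=\beta_n\Big(1+\frac{q-1}{q+1}\,E_m\Gamma(x^n)\Big)+\mathrm O\big(q^{-2m/n}\big).$$

Let $f$ be uniformly distributed in $x^n+t^mL$. If $v(z)<a$, then $v(f(z))=nv(z)$. If $v(z)\ge a$, then $f(z)$ is uniform in $t^mO$. Hence
$$E_m\Gamma(x^n)=\int_{t^aO}\Big(m+\frac1{q-1}-nv(z)\Big)dz=-q^{-a}\Big(na-m+\frac{n-1}{q-1}\Big).$$
The theorem now follows from \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{prop:large} with $\nu=0$, Lemma \ref{lem:discs} and \eqref{eq:LP}, for all $m\ge0$ we have
$$\|\rho-E_m\rho\|_\infty\ll_n q^{-\lceil(m+1)/n\rceil}.$$
Since $E_0\rho=1_{\fc(O)}$, this and \eqref{eq:count} give both inequalities.

Let $\mathbf X$ be the fiber of $\cJ_m(p)$ over a point defined over $\F_q$. Apply the inequalities to the fields $\F_{q^k}((t))$. They give
$$\#\mathbf X(\F_{q^k})=q^{km(n^2-n)}\big(1+\mathrm O(q^{-k})\big).$$
By the Lang--Weil estimate \cite{LW}, $\mathbf X$ has dimension $m(n^2-n)$, and exactly one geometric component has this dimension. It is defined by $mn$ equations in $\mathbb A^{mn^2}$, so no component has smaller dimension. Thus it is a geometrically irreducible complete intersection.

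Companion matrices give a section of $\cJ_m(p)$, and $\cJ_m(p)$ is smooth along this section. So $\mathbf X$ is Cohen--Macaulay and generically smooth, hence geometrically reduced. Finally, $\cJ_m(p)$ is a map of smooth varieties whose fibers have the expected dimension, so it is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By \eqref{eq:count},
$$\#\g_i(O_m)=q^{m\dim\g_i}\int(E_m\rho)^i .$$
For $\varphi=1_{\g(O)}$ all the functions $\rho_\lambda$ are nonnegative, and the one with $\lambda=0$ is $1_{\fc(O)}$. Together with Theorem \ref{B}, this gives $1/4\le\rho\ll_n1$ on $\fc(O)$. The same bounds hold for $E_m\rho$. Taylor's formula now gives
$$\rho^i-(E_m\rho)^i-i(E_m\rho)^{i-1}(\rho-E_m\rho)\asymp_{n,i}(\rho-E_m\rho)^2 .$$
The third term on the left has integral zero. Hence
$$\int\rho^i-\int(E_m\rho)^i\asymp_{n,i}\|\rho-E_m\rho\|_2^2=\sum_{l>m}\|\Delta_l\rho\|_2^2 .$$
The upper bound follows from Corollary \ref{cor:two}.

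For the lower bound put $l=m+1$, and consider the functions
$$f\mapsto\psi(t^{-l}cf(z)),\qquad c\in O_l^\times,\quad z\in O_l .$$
There are $(1-u)q^{2l}$ of them. They are fixed by $\Delta_l$, and they are orthonormal on $\fc(O)$ because $n\ge2$. The substitution $A\mapsto A+z$ and the last part of Theorem \ref{E} show that the integral of each of them against $\rho$ is at least $q^{-2l}/4$. By Bessel's inequality, $\|\Delta_l\rho\|_2^2\ge q^{-2l}/32$.
\end{proof}

\end{document}
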